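\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\PH}{\mathrm{PH}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\orb}{\mathrm{orb}}
\newcommand{\rmD}{\mathrm{D}}
\newcommand{\rmd}{\,\mathrm{d}}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\WC}{\mathcal{W}}
\newcommand{\VC}{\mathcal{V}}
\newcommand{\UC}{\mathcal{U}}
\newcommand{\GC}{\mathcal{G}}
\newcommand{\KC}{\mathcal{K}}
\newcommand{\LC}{\mathcal{L}}
\newcommand{\OC}{\mathcal{O}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title{Robust transitivity of conservative partially hyperbolic diffeomorphisms}
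\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A diffeomorphism is robustly transitive if every diffeomorphism $C^1$-close to it, conservative or not, has a dense orbit. We prove that robust transitivity, and even robust topological mixing, holds on a $C^1$-open and dense set of volume-preserving partially hyperbolic diffeomorphisms, in every center dimension. This was known for one-dimensional center bundles. The proof rests on an escape rate estimate: for an accessible conservative system, the volume of the set of orbits avoiding a given open set decays exponentially, uniformly over all $C^1$-small perturbations. If the system is also center bunched, we show that almost every orbit of every such perturbation is nearly equidistributed with respect to the volume, with exponential bounds on the deviations.
\end{abstract}

\section{Introduction}

One aim of the theory of partially hyperbolic diffeomorphisms, which goes back to Brin and Pesin \cite{BP}, is to decide which forms of indecomposability survive a perturbation. For perturbations that preserve the volume, the answer in the $C^1$-topology is known. Brin \cite{Bri} showed that accessible conservative systems are transitive, and Dolgopyat and Wilkinson \cite{DW} proved that accessibility holds on a $C^1$-open and dense set. Avila, Crovisier and Wilkinson \cite{ACW} then established the $C^1$-density of stable ergodicity. These arguments need the perturbed map to be conservative. Brin's argument, for instance, uses Poincar\'e recurrence at each corner of an $su$-path. A general perturbation can have wandering points and attractors.

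A diffeomorphism is \emph{robustly transitive} if all diffeomorphisms in a $C^1$-neighborhood of it are transitive. Bonatti and D\'iaz \cite{BD} introduced blenders to construct such maps near special systems. The survey \cite{RRU} describes the general question as widely open, and Wilkinson's address \cite{Wil} starts from the particular case of the time-one map of a geodesic flow. Accessibility alone is not sufficient, because Shi \cite{Shi} showed that the partially hyperbolic automorphisms of Heisenberg nilmanifolds, which are accessible and stably ergodic, are not robustly transitive. This leaves the topological counterpart of the Pugh--Shub conjecture:
\begin{quote}
\emph{Is robust transitivity $C^1$-dense among conservative partially hyperbolic diffeomorphisms?}
\end{quote}
Crovisier and Potrie \cite{CP} recently gave a positive answer when the center bundle is one-dimensional. Outside the Anosov case, they also obtain robust minimality of the strong foliations. In dimension three, Tsujii and Zhang \cite{TZ} proved exponential convergence to equilibrium for perturbations, small in a high $C^s$-norm, of the time-one map of a generic conservative Anosov flow. To our knowledge, the question has remained open for all center dimensions greater than one.

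Our approach comes from control theory. To bound invariance entropy from below, Kawan and Da Silva \cite{KD} estimate the volume of the set of initial states that stay near a partially hyperbolic set, uniformly over all inputs. Building on the volume lemma of Bowen and Ruelle \cite{BR} and Young \cite{You}, they approximate the logarithm of this volume by subadditive quantities. This lets them pass to invariant measures, and they relate the vanishing of the resulting rate to the existence of SRB measures. We use the same scheme, with a sequence of perturbations in the role of the input.

In this paper, we answer the question affirmatively in every center dimension. The main step is a substitute for Brin's theorem which tolerates dissipation. If $f$ is a conservative accessible $C^2$-diffeomorphism and $U$ is a nonempty open set, we prove that
\begin{equation}\label{eq_intro}
  \vol\{x : g^k(x)\notin U \mbox{ for } 0\le k<n\}\le C\rme^{-cn}
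\end{equation}
for all $g$ in a $C^1$-neighborhood of $f$. The new point is to run the escape rate estimate in both directions of time. Reversing time costs only the Jacobian of $g^n$, whose exponential rate is small. Hence a failure of \eqref{eq_intro} produces an $f$-invariant measure which avoids $U$ and is of Gibbs type along \emph{both} strong foliations. The support of such a measure is saturated by both foliations, which contradicts accessibility. Robust transitivity then follows with the help of the blenders of \cite{ACW}.

Several ingredients have close predecessors. Large deviation bounds relative to the set of Gibbs $u$-states are due to Dolgopyat \cite{Dol} and, in the $C^1$-category, to Crovisier, Yang and Zhang \cite{CYZ}. The upper semicontinuity of this set was proved by Yang \cite{Yan}. We prove the uniform version that we need directly, using a martingale argument in the spirit of \cite{CE}. The link between small volume contraction and the SRB property of the inverse map is familiar from Ruelle's work on entropy production \cite{Rue}. Our treatment of the center bunched case adapts the julienne technique of \cite{GPS,BW} from saturated sets to possibly singular measures.

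Section \ref{sec_statement} lists the assumptions and states the results, and Section \ref{sec_proof} proves them. Examples follow in Section \ref{sec_examples}, and further consequences and open questions in Section \ref{sec_remarks}. Two auxiliary lemmas and the proof of a volume lemma are placed in Section \ref{sec_appendix} (Appendix).

\paragraph{Notation.} Throughout, $M$ is a closed connected Riemannian manifold of dimension $d$, and $\vol$ is a fixed smooth volume of total mass one. The space of $C^r$-diffeomorphisms is $\Diff^r(M)$, and those preserving $\vol$ are called \emph{conservative}. For a linear map $A$, we let $\|A\|$ be its norm and $m(A)=\min_{|v|=1}|Av|$ its conorm. For a function, $\|\cdot\|$ is the supremum norm. Closed balls in $M$ are written $B(x,r)$. If $L$ is an immersed submanifold, then $\vol_L$ is its induced Riemannian volume and $B_L(x,r)$ is a closed ball in its intrinsic metric. Probability measures on $M$ carry the weak$^*$-topology. The letter $C$ denotes positive constants which may change from line to line.

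\section{Assumptions and statement of the main result}\label{sec_statement}

A diffeomorphism $f$ is \emph{partially hyperbolic} if there is a continuous $\rmD f$-invariant splitting $TM=E^s\oplus E^c\oplus E^u$ such that, for a suitable Riemannian metric and at every point,
\begin{equation*}
  \|\rmD f_{|E^s}\|<\min\{1,m(\rmD f_{|E^c})\},\qquad \max\{1,\|\rmD f_{|E^c}\|\}<m(\rmD f_{|E^u}).
\end{equation*}
We assume that all three bundles are nontrivial, since the Anosov case is classical. We put $d_s:=\dim E^s$ and $d_u:=\dim E^u$. The set of conservative partially hyperbolic $C^r$-diffeomorphisms is denoted by $\PH^r_{\vol}(M)$.

The bundles $E^s$ and $E^u$ integrate uniquely to the strong foliations $\WC^s$ and $\WC^u$. We write $d^u$ and $\vol^u$ for the distance and the volume in the leaves of $\WC^u$, and $\WC^u(x,r)$ for the closed ball of radius $r$ in the leaf of $x$. The same notation is used for $\WC^s$. The strong foliations of a nearby map $g$ are $\WC^s_g$ and $\WC^u_g$. The symbols $W^s$ and $W^u$ are reserved for the full stable and unstable sets of hyperbolic sets. A \emph{horseshoe} is an infinite, transitive, locally maximal, totally disconnected hyperbolic set $\Lambda$, and $\Lambda_g$ is its continuation.

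We use the following properties of $f$:
\begin{enumerate}
\item[(P1)] $f\in\PH^2_{\vol}(M)$.
\item[(P2)] $f$ is \emph{accessible}: any two points are joined by a path made of finitely many arcs, each in a leaf of $\WC^s$ or $\WC^u$.
\item[(P3)] $f$ is \emph{center bunched}: the metric can be chosen so that, in addition,
\begin{equation*}
  \|\rmD f_{|E^s}\|\,\|\rmD f_{|E^c}\|<m(\rmD f_{|E^c}),\qquad \|\rmD f_{|E^c}\|<m(\rmD f_{|E^u})\,m(\rmD f_{|E^c}).
\end{equation*}
\item[(P4)] $f$ has a dominated splitting $TM=E^-\oplus E^+$ and two homoclinically related horseshoes $\Lambda^s,\Lambda^u$ of unstable dimension $\dim E^+$ which are \emph{blenders}. This means that there are nonempty open sets $O^s,O^u\subset M$ and $R>0$ such that, for all $g$ in a neighborhood of $f$ in $\Diff^1(M)$,
\begin{align*}
  \WC^u_g(z,R)\cap W^s_{\loc}(\Lambda^s_g)\ne\emptyset&\quad\mbox{for all } z\in O^s,\\
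  \WC^s_g(z,R)\cap W^u_{\loc}(\Lambda^u_g)\ne\emptyset&\quad\mbox{for all } z\in O^u.
\end{align*}
\end{enumerate}
Each of these properties passes from $f$ to $f^{-1}$. The main result assumes none of them.

\begin{theorem}\label{thm_main}
There is an open set $\OC\subset\Diff^1(M)$, consisting of topologically mixing diffeomorphisms, such that $\OC\cap\PH^r_{\vol}(M)$ is $C^1$-dense in $\PH^r_{\vol}(M)$ for every $1\le r\le\infty$.
\end{theorem}

The estimates behind this theorem allow the perturbation to depend on time. For a sequence $\bg=(g_k)_{k\ge0}$ of diffeomorphisms and a function $\psi$, we put
\begin{equation*}
  \varphi_{n,\bg}:=g_{n-1}\circ\cdots\circ g_0,\qquad S_n^{\bg}\psi:=\sum_{k=0}^{n-1}\psi\circ\varphi_{k,\bg},\qquad e_n(\bg,x):=\frac1n\sum_{k=0}^{n-1}\delta_{\varphi_{k,\bg}(x)}.
\end{equation*}
For the constant sequence $g_k=f$ we write $S_n\psi$.

\begin{theorem}\label{thm_escape}
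Assume (P1) and (P2), and let $U\subset M$ be open and nonempty. There are a neighborhood $\VC$ of $f$ in $\Diff^1(M)$ and constants $\tau,c,C>0$ such that
\begin{equation*}
  \vol\{x : e_n(\bg,x)(U)\le\tau\}\le C\rme^{-cn}
\end{equation*}
for all $n\ge1$ and all sequences $\bg$ in $\VC$.
\end{theorem}

\begin{theorem}\label{thm_stable}
Assume (P1), (P2) and (P3). Let $\phi:M\to\mathbb{R}$ be continuous and $\ep>0$. There are a neighborhood $\VC$ of $f$ in $\Diff^1(M)$ and constants $c,C>0$ such that
\begin{equation*}
  \vol\Bigl\{x : \Bigl|\frac1nS_n^{\bg}\phi(x)-\int\phi\rmd\vol\Bigr|\ge\ep\Bigr\}\le C\rme^{-cn}
\end{equation*}
for all $n\ge1$ and all sequences $\bg$ in $\VC$.
\end{theorem}

\begin{remark}
By the Borel--Cantelli lemma, Theorem \ref{thm_escape} shows that almost every orbit of every $g\in\VC$ visits $U$ with lower frequency at least $\tau$. Likewise, Theorem \ref{thm_stable} shows that the volume is statistically stable: if $g_j\to f$ in $\Diff^1(M)$ and $\mu_j$ is a physical measure of $g_j$, then $\mu_j\to\vol$.
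\end{remark}

\section{Proof of the main result}\label{sec_proof}

Property (P1) is assumed in Subsections \ref{sub_leaf}--\ref{sub_unique}. The argument has five steps:
\begin{enumerate}
\item[(1)] In Subsection \ref{sub_leaf}, we consider functions with mean zero on unstable plaques. We show that their Birkhoff averages under $f$ are small outside an exponentially small part of each unstable disk.
\item[(2)] In Subsection \ref{sub_subadd}, we express this estimate through a quantity which is subadditive up to a small error. It is then determined at a finite time, and so it persists under $C^1$-perturbations.
\item[(3)] In Subsection \ref{sub_reverse}, we reverse time. Outside a set of exponentially small volume, the empirical measures are close to measures of Gibbs type along both strong foliations. This gives Theorem \ref{thm_escape}.
\item[(4)] In Subsection \ref{sub_unique}, a volume lemma shows that under (P2) and (P3) the volume is the only such measure. This gives Theorem \ref{thm_stable}, which is not needed for Theorem \ref{thm_main}.
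\item[(5)] In Subsection \ref{sub_blender}, we combine Theorem \ref{thm_escape} with blenders.
\end{enumerate}

\subsection{An estimate on unstable leaves}\label{sub_leaf}

The unstable determinant $J^u(x):=|\det\rmD f(x)_{|E^u(x)}|$ is H\"older continuous. Therefore, for $y\in\WC^u(x)$, the product
\begin{equation*}
  \Delta(x,y):=\prod_{k=1}^{\infty}\frac{J^u(f^{-k}x)}{J^u(f^{-k}y)}
\end{equation*}
converges, and it stays away from $0$ and $\infty$ when $d^u(x,y)$ is bounded. The measures $\varrho_x:=\Delta(x,\cdot)\vol^u$ on the leaves $\WC^u(x)$ satisfy
\begin{equation}\label{eq_leafmeasure}
  \varrho_y=\Delta(y,x)\varrho_x\quad\mbox{for } y\in\WC^u(x),\qquad f_*\varrho_x=J^u(x)^{-1}\varrho_{f(x)}.
\end{equation}
A \emph{$u$-box} is the image $B$ of $(-1,1)^{d_u}\times(-1,1)^{d-d_u}$ under a foliation chart of $\WC^u$ which extends past the closed cube. Its plaques $P_t$ are indexed by $t\in(-1,1)^{d-d_u}$. Let $p_t$ be the normalized restriction of $\varrho_x$ to $P_t$, where $x\in P_t$. It does not depend on the choice of $x$, and it varies continuously with $t$.

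\begin{definition}
A probability measure $\mu$ is \emph{$u$-Gibbs} if on every $u$-box $B$ it has the form $\mu_{|B}=\int p_t\rmd\hat\mu(t)$ for some measure $\hat\mu$. A \emph{$u$-test function} is a continuous function $\psi$ with compact support in a $u$-box such that $\int\psi\rmd p_t=0$ for all $t$. The corresponding notions for $f^{-1}$ are called \emph{$s$-Gibbs} and \emph{$s$-test function}. We let $\GC$ be the set of $f$-invariant probability measures which are both $u$-Gibbs and $s$-Gibbs.
\end{definition}

A probability measure is $u$-Gibbs if and only if it annihilates all $u$-test functions (Lemma \ref{lem_test}). In particular, $\GC$ is compact. We use the classical fact that $\vol\in\GC$. It follows from the absolute continuity of the strong foliations and the invariance of $\vol$, see \cite{BP,PS} and \cite[Ch.~11]{BDV}.

\begin{lemma}\label{lem_leaf}
Let $\psi\ne0$ be a $u$-test function and $\ep>0$. There are $c,C>0$ such that for all $x\in M$ and $n\ge1$,
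\begin{equation*}
  \vol^u\{y\in\WC^u(x,4) : |S_n\psi(y)|>\ep n\}\le C\rme^{-cn}.
\end{equation*}
\end{lemma}

\begin{proof}
Let $B$ be the box of $\psi$ and let $D$ bound the $d^u$-diameter of its plaques. Choose $\lambda<1$ such that $f^{-1}$ contracts $d^u$ by the factor $\lambda$. Fix $N$ so large that $\psi$ varies by at most $\ep/2$ between points at distance at most $D\lambda^N/(1-\lambda)$. Fix also $0\le i<N$ and $q\ge1$, and put $n_j:=i+jN$.

We define a Markov chain $y_0,\ldots,y_q$ on the leaf $\WC^u(x)$. If $f^{n_j}y_j\notin B$, put $y_{j+1}:=y_j$. If $f^{n_j}y_j\in P_t$, choose $f^{n_j}y_{j+1}$ at random according to $p_t$. By \eqref{eq_leafmeasure}, the restriction of $f^{n_j}_*\varrho_x$ to each plaque $P_t$ of the image leaf is proportional to $p_t$. Hence each step of the chain preserves the $\sigma$-finite measure $\varrho_x$.

The step from $y_l$ to $y_{l+1}$ moves the orbit by at most $D$ at time $n_l$, and by at most $D\lambda^{n_l-k}$ at an earlier time $k$. Summing over $l$ gives
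\begin{equation}\label{eq_moves}
  d^u(y_q,y_0)\le\frac{D}{1-\lambda},\qquad d^u(f^{n_j}y_q,f^{n_j}y_{j+1})\le\frac{D\lambda^N}{1-\lambda}\quad(0\le j<q).
\end{equation}
The variables $\xi_j:=\psi(f^{n_j}y_{j+1})$ are bounded by $\|\psi\|$. Since $\psi$ is a test function, $\xi_j$ has conditional mean zero given $y_0,\ldots,y_j$. For every starting point $y_0$, Azuma's inequality therefore gives
\begin{equation*}
  \mathbb{P}_{y_0}\Bigl(\Bigl|\sum_{j<q}\xi_j\Bigr|>\frac{\ep q}{2}\Bigr)\le2\exp\Bigl(-\frac{\ep^2q}{8\|\psi\|^2}\Bigr).
\end{equation*}
Let $A$ be the set of $y\in\WC^u(x,4)$ with $|\sum_{j<q}\psi(f^{n_j}y)|>\ep q$. If $y_q\in A$, then \eqref{eq_moves} shows that $|\sum_{j<q}\xi_j|>\ep q/2$ and that $y_0\in\WC^u(x,R_0)$, where $R_0:=4+D/(1-\lambda)$. Thus
\begin{equation*}
  \varrho_x(A)=\int\mathbb{P}_{y_0}(y_q\in A)\rmd\varrho_x(y_0)\le2\varrho_x(\WC^u(x,R_0))\exp\Bigl(-\frac{\ep^2q}{8\|\psi\|^2}\Bigr).
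\end{equation*}
The numbers $\varrho_x(\WC^u(x,R_0))$ are bounded, and $\varrho_x$ is uniformly comparable to $\vol^u$ on $\WC^u(x,4)$. Finally, split $S_n\psi$ according to the $N$ residue classes of time. If $|S_n\psi(y)|>\ep n$, then the average over one of the classes exceeds $\ep$ in absolute value, and each class has at least $n/N-1$ terms.
\end{proof}

\subsection{Subadditivity and passage to perturbations}\label{sub_subadd}

For $\eta>0$, consider the cone field of vectors $v=v^s+v^c+v^u$ with $\max\{|v^s|,|v^c|\}\le\eta|v^u|$. Let $\LC_\eta$ be the class of complete, connected, injectively immersed $C^1$-submanifolds of dimension $d_u$ tangent to this cone field. It contains the leaves of $\WC^u$.

We multiply the metric by a large constant, so that on balls of radius $10$ the exponential charts are almost isometric and $E^u$ is almost constant. Then there are $\eta_0>0$, $K\ge1$ and $\lambda<1$ such that the following holds for all $\eta\le\eta_0$ and $L\in\LC_\eta$:
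\begin{enumerate}
\item[(a)] $K^{-1}\le\vol_L(B_L(z,1))\le K$ for all $z\in L$.
\item[(b)] If $g$ lies in a $C^1$-neighborhood of $f$ which depends only on $\eta$, then $g(L)\in\LC_\eta$, and $g^{-1}:g(L)\to L$ contracts intrinsic distances by the factor $\lambda$.
\item[(c)] Let $F>0$ be a continuous function on $M$. If $\eta$ is small enough, depending only on $F$, then
\begin{equation*}
  \int_{B_L(z,2)}F\rmd\vol_L\le K\int_{\WC^u(z,4)}F\rmd\vol^u\quad\mbox{for all } z\in L.
\end{equation*}
\end{enumerate}
Statement (b) is the usual invariance of cone fields. For (a) and (c), work in the exponential chart at $z$. There, $B_L(z,2)$ lies in a graph of small slope over the ball of radius $3$ in $E^u(z)$, and this graph is contained in $B_L(z,4)$. As $\eta\to0$, these graphs converge, uniformly in $L$ and $z$, to the graph which describes $\WC^u(z)$. Indeed, the Arzel\`a--Ascoli theorem provides limits, each limit is tangent to $E^u$, and $E^u$ is uniquely integrable.

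Call a continuous function $\psi$ \emph{negligible} if for every $\ep>0$ there are a neighborhood $\VC$ of $f$ in $\Diff^1(M)$ and $c,C>0$ such that
\begin{equation}\label{eq_negligible}
  \vol\{x : |S_n^{\bg}\psi(x)|>\ep n\}\le C\rme^{-cn}
\end{equation}
for all $n\ge1$ and all sequences $\bg$ in $\VC$.

\begin{proposition}\label{prop_u}
Every $u$-test function is negligible.
\end{proposition}

\begin{proof}
Let $\psi\ne0$ be a $u$-test function and $\ep>0$. The proof has three steps.

\emph{Step 1: an exponential moment for $f$.} Let $c_0$ be the rate given by Lemma \ref{lem_leaf} for $\ep/2$. Put $\sigma:=c_0/(2\|\psi\|)$ and $h:=\sigma(\psi-\ep)$. Where $|S_N\psi|\le\ep N/2$, we have $S_Nh\le-\sigma\ep N/2$, and everywhere $S_Nh\le c_0N/2$. With $a:=\min\{\sigma\ep,c_0\}/2$, the lemma gives a constant $C_1$ such that
\begin{equation}\label{eq_moment}
  \int_{\WC^u(z,4)}\rme^{S_Nh}\rmd\vol^u\le C_1\rme^{-aN}\quad\mbox{for all } z\in M,\ N\ge1.
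\end{equation}

\emph{Step 2: choice of a time scale.} Let $\omega$ be a common modulus of continuity of $h$ and $\log J^u$. Then $\Omega_N:=2+2\sum_{j=1}^N\omega(\lambda^j)$ is $o(N)$. Fix $N$ with
\begin{equation}\label{eq_N}
  2K^2C_1\rme^{\Omega_N}\rme^{-aN}\le\rme^{-aN/2}.
\end{equation}
Next choose $\eta$, and then $\VC$, so small that (b) holds on $\VC$ together with the following two conditions. First, for $g\in\VC$ and $L\in\LC_\eta$, the Jacobian of $g_{|L}$ differs from $J^u$ by a factor of at most $\rme^{1/N}$ at each point. Second, for all sequences $\bg$ in $\VC$, all $L\in\LC_\eta$ and all $z\in L$,
\begin{equation}\label{eq_onestep}
  \int_{B_L(z,2)}\rme^{S_N^{\bg}h}\rmd\vol_L\le2KC_1\rme^{-aN}.
\end{equation}
The second condition can be met by (c) and \eqref{eq_moment}, since $S_N^{\bg}h$ is uniformly close to $S_Nh$ when $\VC$ is small.

\emph{Step 3: iteration.} Put
\begin{equation*}
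  Z_k:=\sup_{\bg,L,z}\int_{B_L(z,1)}\exp\bigl(S_{kN}^{\bg}h\bigr)\rmd\vol_L,
\end{equation*}
where $\bg$ ranges over the sequences in $\VC$, $L$ over $\LC_\eta$, and $z$ over $L$. Fix $\bg$, $L$ and $z$. Let $G:=\varphi_{N,\bg}$, $L':=G(L)$ and $\bg':=(g_{k+N})_{k\ge0}$. On $L'$ define
\begin{equation*}
  w:=\frac{\exp(S_N^{\bg}h)}{|\det\rmD G_{|TL}|}\circ G^{-1},\qquad F:=\exp\bigl(S_{kN}^{\bg'}h\bigr).
\end{equation*}
If $y',z'\in L'$ are at intrinsic distance at most $1$, then their preimages at time $j$ are at distance at most $\lambda^{N-j}$. Hence $w(y')\le\rme^{\Omega_N}w(z')$. Moreover, if in this situation $y'\in G(B_L(z,1))$, then $z'\in G(B_L(z,2))$. A change of variables, (a) and Fubini's theorem now give
\begin{align*}
  \int_{B_L(z,1)}\exp\bigl(S_{(k+1)N}^{\bg}h\bigr)\rmd\vol_L
  &=\int_{G(B_L(z,1))}wF\rmd\vol_{L'}\\
  &\le K\int_{G(B_L(z,2))}\Bigl(\int_{B_{L'}(z',1)}wF\rmd\vol_{L'}\Bigr)\rmd\vol_{L'}(z')\\
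  &\le K\rme^{\Omega_N}Z_k\int_{G(B_L(z,2))}w\rmd\vol_{L'}\\
  &=K\rme^{\Omega_N}Z_k\int_{B_L(z,2)}\rme^{S_N^{\bg}h}\rmd\vol_L.
\end{align*}
By \eqref{eq_N} and \eqref{eq_onestep}, we obtain $Z_{k+1}\le\rme^{-aN/2}Z_k$, and so $Z_k\le K\rme^{-akN/2}$.

Cover $M$ by finitely many $u$-boxes whose plaques have diameter less than $1$. Since $\vol$ is $u$-Gibbs, we have $\int\exp(S^{\bg}_{kN}h)\rmd\vol\le CZ_k$. Writing $n=kN+i$ with $0\le i<N$, we arrive at
\begin{equation*}
  \vol\{S_n^{\bg}\psi>\ep n\}\le\int\rme^{S_n^{\bg}h}\rmd\vol\le C\rme^{-an/2}.
\end{equation*}
The same argument applies to $-\psi$.
\end{proof}

\subsection{Time reversal and uniform escape rates}\label{sub_reverse}

The next proposition uses that the perturbations are almost conservative.

\begin{proposition}\label{prop_s}
Every $s$-test function is negligible. So is $\phi\circ f-\phi$ for every continuous $\phi$.
\end{proposition}

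\begin{proof}
Let $\psi$ be an $s$-test function and $\ep>0$. Proposition \ref{prop_u}, applied to $f^{-1}$, gives a neighborhood $\VC'$ of $f^{-1}$ and constants $c,C$ for which \eqref{eq_negligible} holds. Let $\VC$ be the set of all $g$ such that $g^{-1}\in\VC'$ and the Jacobian of $g^{-1}$ with respect to $\vol$ is everywhere less than $\rme^{c/2}$. This is a neighborhood of $f$, because $f$ is conservative.

Given $n$ and a sequence $\bg$ in $\VC$, let $\bg'$ be a sequence in $\VC'$ which begins with $g_{n-2}^{-1},\ldots,g_0^{-1}$. Then $S_n^{\bg}\psi=(S_n^{\bg'}\psi)\circ\varphi_{n-1,\bg}$. Consequently,
\begin{equation*}
  \vol\{|S_n^{\bg}\psi|>\ep n\}=\vol\bigl(\varphi_{n-1,\bg}^{-1}\{|S_n^{\bg'}\psi|>\ep n\}\bigr)\le\rme^{cn/2}\cdot C\rme^{-cn}.
\end{equation*}
The second assertion follows from the telescoping estimate
\begin{equation*}
  \|S_n^{\bg}(\phi\circ f-\phi)\|\le2\|\phi\|+n\sup_{g\in\VC}\|\phi\circ f-\phi\circ g\|.\qedhere
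\end{equation*}
\end{proof}

\begin{proposition}\label{prop_deviation}
Let $\KC$ be a closed set of probability measures on $M$ which is disjoint from $\GC$. There are a neighborhood $\VC$ of $f$ in $\Diff^1(M)$ and $c,C>0$ such that
\begin{equation*}
  \vol\{x : e_n(\bg,x)\in\KC\}\le C\rme^{-cn}
\end{equation*}
for all $n\ge1$ and all sequences $\bg$ in $\VC$.
\end{proposition}

\begin{proof}
Each $\mu\in\KC$ fails to be $u$-Gibbs, $s$-Gibbs or $f$-invariant. By Lemma \ref{lem_test} and Propositions \ref{prop_u} and \ref{prop_s}, there is a negligible function $\psi$ with $\int\psi\rmd\mu\ne0$. Since $\KC$ is compact, we find negligible functions $\psi_1,\ldots,\psi_l$ and $\ep>0$ such that $\max_i|\int\psi_i\rmd\mu|>\ep$ for all $\mu\in\KC$. Thus $e_n(\bg,x)\in\KC$ implies $|S_n^{\bg}\psi_i(x)|>\ep n$ for some $i$, and \eqref{eq_negligible} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_escape}]
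Let $\mu\in\GC$. On a $u$-box we have $\mu=\int p_t\rmd\hat\mu(t)$, where $p_t$ has full support in $P_t$ and depends continuously on $t$. Hence the support of $\mu$ is a union of leaves of $\WC^u$. For the same reason it is a union of leaves of $\WC^s$. By (P2), it equals $M$.

Choose a nonzero continuous function $\phi$ with $0\le\phi\le1$ and support in $U$. As $\GC$ is compact and nonempty, the number $\tau:=\frac12\min_{\mu\in\GC}\int\phi\rmd\mu$ is positive. The set $\KC:=\{\mu:\int\phi\rmd\mu\le\tau\}$ is closed, is disjoint from $\GC$, and contains every $\mu$ with $\mu(U)\le\tau$. Now apply Proposition \ref{prop_deviation}.
\end{proof}

\subsection{A volume lemma and uniqueness in the center bunched case}\label{sub_unique}

In this subsection we also assume (P3). We can then choose positive continuous functions $\alpha,\beta,\gamma$ on $M$ with
\begin{equation}\label{eq_rates}
  \|\rmD f_{|E^s}\|<\alpha<\min\{1,\gamma\},\quad \gamma<m(\rmD f_{|E^c}),\quad \|\rmD f_{|E^c}\|<\beta<m(\rmD f_{|E^u}),\quad \alpha\beta<\gamma.
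\end{equation}
Fix $x\in M$ and a small $r>0$. Write $x_k:=f^k(x)$ and $\alpha_k:=\alpha(x_0)\cdots\alpha(x_{k-1})$, and define $\beta_k$ and $\gamma_k$ in the same way. Let $n$ be the least integer with $\alpha_n\le r\gamma_n$. Then $n\to\infty$ as $r\to0$, uniformly in $x$, and $r\le C\alpha_n/\gamma_n$. Let $\kappa<1$ be an upper bound for the functions $\alpha/\gamma$ and $\alpha\beta/\gamma$. We obtain
\begin{equation}\label{eq_small}
  r\beta_k\le C\kappa^n\quad\mbox{for } 0\le k\le n.
\end{equation}
For $y\in M$ and $K\ge1$, we define a Bowen ball with time-dependent radius, and a reference volume, by
\begin{equation*}
  T(y,K):=\{z : d(f^kz,f^ky)\le Kr\beta_k\mbox{ for } 0\le k\le n\},\qquad V:=\frac{(r\beta_n)^{d_u}}{\prod_{k<n}J^u(x_k)}.
\end{equation*}
The weights $\beta_k$ always refer to the orbit of $x$. The following volume lemma is proved in Subsection \ref{sub_volume}.

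\begin{lemma}\label{lem_volume}
There are $\delta_0>0$ and $K_0\ge1$ with the following property. For every $K\ge1$ there are $K'\ge1$ and $r_0>0$ such that for all $x\in M$, $r<r_0$, $\delta\le\delta_0$ and $y\in\WC^s(x,\delta)$:
\begin{enumerate}
\item[(i)] If $z\in T(y,K)$, then $\vol^u(\WC^u(z,\delta_0)\cap T(y,K))\le K'V$.
\item[(ii)] If $z\in B(x,r)$, then $\vol^u(\WC^u(z,K_0r)\cap T(x,K_0))\ge V/K_0$.
\item[(iii)] If $z\in T(x,K)$, there is $z'\in\WC^s(z,K_0\delta)$ with $\WC^s(z',r)\subset T(y,K')$.
\end{enumerate}
\end{lemma}

\begin{proposition}\label{prop_harnack}
There are $\delta,r_1>0$ and $K_*\ge1$ such that every $\mu\in\GC$ satisfies
\begin{equation}\label{eq_harnack}
  \mu(B(x,r))\le K_*\,\mu(B(y,K_*r))
\end{equation}
for all $x\in M$, $y\in\WC^s(x,\delta)\cup\WC^u(x,\delta)$ and $r<r_1$.
\end{proposition}

\begin{proof}
Passing to $f^{-1}$ exchanges the two foliations and leaves $\GC$ unchanged. So it suffices to treat $y\in\WC^s(x,\delta)$.

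Cover $M$ by finitely many $u$-boxes, and by finitely many $s$-boxes, with plaques of intrinsic diameter less than $\delta_0$. We take them small enough that the intrinsic distance between two points of a plaque is at most twice their distance in $M$. Choose $\delta\le\delta_0$ such that each ball $B(x,10K_0\delta)$ lies in one of the $u$-boxes and in one of the $s$-boxes. For small $r$, all sets used below lie in this ball. The leaf disks centered at $z$ or $z'$ in Lemma \ref{lem_volume}(ii) and (iii) then lie in the plaque of $z$. We apply Lemma \ref{lem_compare} three times.

An unstable plaque which meets $B(x,r)$ does so in a set of volume at most $Cr^{d_u}$. By Lemma \ref{lem_volume}(ii), it meets $T(x,K_0)$ in a set of volume at least $V/K_0$. Hence
\begin{equation*}
  \mu(B(x,r))\le C\,r^{d_u}V^{-1}\mu(T(x,K_0)).
\end{equation*}
A stable plaque which meets $T(x,K_0)\subset B(x,K_0r)$ does so in a set of volume at most $Cr^{d_s}$. Let $K_1$ be the constant $K'$ belonging to $K=K_0$. By Lemma \ref{lem_volume}(iii), the plaque meets $T(y,K_1)$ in a set of volume at least $r^{d_s}/C$. Hence
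\begin{equation*}
  \mu(T(x,K_0))\le C\mu(T(y,K_1)).
\end{equation*}
An unstable plaque which meets $T(y,K_1)$ does so in a set of volume at most $CV$, by Lemma \ref{lem_volume}(i). It meets $B(y,(K_1+1)r)$ in a set of volume at least $r^{d_u}/C$. Hence
\begin{equation*}
  \mu(T(y,K_1))\le C\,Vr^{-d_u}\mu(B(y,(K_1+1)r)).
\end{equation*}
The three inequalities together give \eqref{eq_harnack}.
\end{proof}

\begin{proposition}\label{prop_unique}
Under (P1), (P2) and (P3), we have $\GC=\{\vol\}$.
\end{proposition}

\begin{proof}
Let $\mu\in\GC$ and $x\in M$. Let $A_j$ be the compact set of points reachable from $x$ along $j$ strong stable or unstable arcs of length at most $\delta$. These sets exhaust $M$ by (P2), so $\vol(A_j)>0$ for some $j$. For $y\in A_j$ and small $r$, iterating \eqref{eq_harnack} gives $\mu(B(x,r))\le K_*^j\mu(B(y,K_*^jr))$. We integrate over $y$ and use Fubini's theorem:
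\begin{equation*}
  \vol(A_j)\,\mu(B(x,r))\le K_*^j\int\vol(B(z,K_*^jr))\rmd\mu(z)\le CK_*^{j(d+1)}r^d.
\end{equation*}
Thus $\limsup_{r\to0}\mu(B(x,r))/r^d$ is finite at every $x$. This implies $\mu\ll\vol$, see \cite[Thm.~2.12]{Mat}. By the theorem of Burns and Wilkinson \cite{BW}, a diffeomorphism with (P1), (P2) and (P3) is ergodic with respect to $\vol$. Since $\mu$ is invariant, $\mu=\vol$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_stable}]
Apply Proposition \ref{prop_deviation} to $\KC=\{\mu:|\int\phi\rmd\mu-\int\phi\rmd\vol|\ge\ep\}$. This set is disjoint from $\GC$ by Proposition \ref{prop_unique}.
\end{proof}

\subsection{Blenders and proof of the main result}\label{sub_blender}

\begin{proposition}\label{prop_criterion}
If $f$ satisfies (P1), (P2) and (P4), then every $g$ in a neighborhood of $f$ in $\Diff^1(M)$ is topologically mixing.
\end{proposition}

\begin{proof}
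Fix a periodic point $p\in\Lambda^s$ of period $k$, and let $p_g$ be its continuation.

\emph{Step 1: the stable and unstable sets of $\orb(p_g)$ are dense for all $g$ near $f$.} Let $A\subset M$ be open and nonempty. We apply Theorem \ref{thm_escape} with $U=O^s$, so the resulting neighborhood of $f$ does not depend on $A$. For $g$ in this neighborhood, there is a point $z\in A$ with $g^n(z)\in O^s$ for infinitely many $n$. For large such $n$, the set $g^{-n}(\WC^u_g(g^nz,R))$ lies in $A$, and by (P4) it meets $W^s(\Lambda^s_g)$. Hence $W^s(\Lambda^s_g)$ is dense. Theorem \ref{thm_escape} for $f^{-1}$ and $U=O^u$ shows in the same way that $W^u(\Lambda^u_g)$ is dense.

Both horseshoes remain homoclinically related to $\orb(p_g)$. By the inclination lemma, the closure of $W^s(\orb(p_g))$ contains $W^s(\Lambda^s_g)$, and the closure of $W^u(\orb(p_g))$ contains $W^u(\Lambda^u_g)$.

\emph{Step 2: for the map $f$ and all $p',p''\in\orb(p)$, the manifolds $W^u(p')$ and $W^s(p'')$ have a transverse intersection.} The map $f^k$ satisfies (P1) and (P2), so it is transitive by Theorem \ref{thm_escape}. By Step 1, the closure of one of the $k$ manifolds $W^u(p')$ has nonempty interior. This closure is $f^k$-invariant, hence equal to $M$. Applying $f$, we see that every $W^u(p')$ is dense.

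Let $\Lambda_1,\ldots,\Lambda_l$ be the transitive pieces in the spectral decomposition of $\Lambda^s$ for $f^k$. They are permuted cyclically by $f$, so each contains a point of $\orb(p)$. Taking the local stable sets to be compact, we obtain relatively closed sets
\begin{equation*}
  Y_j:=\{z\in O^s : \WC^u(z,R)\cap W^s_{\loc}(\Lambda_j)\ne\emptyset\}
\end{equation*}
which cover $O^s$. One of them, say $Y_j$, has nonempty interior. Choose $q\in\Lambda_j\cap\orb(p)$.

Each $W^u(p')$ meets $Y_j$ and is a union of leaves of $\WC^u$, so it meets $W^s_{\loc}(\Lambda_j)$. By domination, $W^u(p')$ is everywhere tangent to $E^+$, and the stable manifolds of $\Lambda_j$ are everywhere tangent to $E^-$. Thus the intersection is transverse. Since $q$ is a fixed point of $f^k$ in the transitive piece $\Lambda_j$, the manifold $W^s(q)$ accumulates in the $C^1$-topology on every local stable manifold of $\Lambda_j$. Therefore $W^u(p')$ has a transverse intersection with $W^s(q)$. This holds for all $p'$, and applying powers of $f$ gives the claim.

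\emph{Step 3.} The finitely many transverse intersections of Step 2 persist for $g$ near $f$. By Step 1 and the inclination lemma, each of $W^s(p_g)$ and $W^u(p_g)$ is then dense. Let $A,A'$ be nonempty open sets and $0\le i<k$. The set $g^i(A)$ meets $W^s(p_g)$ and $A'$ meets $W^u(p_g)$. The inclination lemma gives $g^{i+kn}(A)\cap A'\ne\emptyset$ for all large $n$. Hence $g$ is topologically mixing.
\end{proof}

It remains to see that the hypotheses of Proposition \ref{prop_criterion} hold densely. For this we quote five results.
\begin{enumerate}
\item[(F1)] Conservative $C^\infty$-diffeomorphisms are $C^1$-dense among conservative $C^1$-diffeomorphisms \cite{Avi}.
\item[(F2)] Accessibility holds on a $C^1$-open and dense subset of $\PH^1_{\vol}(M)$ \cite{DW}.
\item[(F3)] A $C^1$-open and dense subset of $\PH^2_{\vol}(M)$ consists of ergodic maps having a dominated splitting $E^-\oplus E^+$ such that the Lyapunov exponents of $\vol$ are negative on $E^-$ and positive on $E^+$ \cite[Thm.~A$'$]{ACW}.
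\item[(F4)] Let $f\in\PH^2_{\vol}(M)$ be ergodic, with $i$ positive and $d-i$ negative Lyapunov exponents. Then $f$ is a $C^1$-limit of conservative maps having a horseshoe of unstable dimension $i$ with the property required of $\Lambda^s$ in (P4) \cite[Thms.~B$'$ and C]{ACW}.
\item[(F5)] For a $C^1$-generic conservative diffeomorphism, any two hyperbolic periodic orbits of the same unstable dimension are homoclinically related. This is a standard consequence of the connecting lemma for pseudo-orbits \cite{BC}.
\end{enumerate}
We recall how (F4) is obtained from the two theorems cited. Theorem B$'$ gives a conservative $C^1$-perturbation with an affine horseshoe. Its linear part is constant and diagonal, and its entropy and exponents approximate those of $\vol$ as well as we like. By Pesin's formula, the horseshoe satisfies the entropy hypothesis of Theorem C. That theorem turns it into a $(d-d_u)$-stable blender by a further conservative perturbation. The local stable set of such a blender meets every $1$-Lipschitz graph across a box around a $d_u$-dimensional strong unstable disk, and it does so for all $g$ in a neighborhood in $\Diff^1(M)$. The leaves of $\WC^u_g$ passing near the center of the box contain such graphs. If $i=d_u$, the required property holds for any horseshoe of unstable dimension $i$, by transversality.

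\begin{proof}[Proof of Theorem \ref{thm_main}]
Let $\UC\subset\PH^1_{\vol}(M)$ be $C^1$-open and nonempty. We shrink $\UC$ several times. By (F2), we may assume that all its elements are accessible. By (F1) and (F3), it contains an ergodic $C^2$-map $f_1$ with a splitting $E^-\oplus E^+$ as in (F3). Put $i:=\dim E^+$. By the subadditive ergodic theorem, there is $N$ with
\begin{equation*}
  \int\log\|\rmD f_1^N{}_{|E^-}\|\rmd\vol<0,\qquad \int\log\|\rmD f_1^{-N}{}_{|E^+}\|\rmd\vol<0.
\end{equation*}
Shrink $\UC$ around $f_1$ so that the dominated splitting and these inequalities persist. Then every ergodic element of $\UC$ has $i$ positive and $d-i$ negative exponents.

The blender property is $C^1$-open. So by (F4) we may shrink $\UC$ until all its elements have a blender $\Lambda^s$ of unstable dimension $i$. By (F1) and (F3), the new set still contains an ergodic $C^2$-map. Applying (F4) to its inverse and shrinking again, we also obtain a blender $\Lambda^u$ of unstable dimension $i$. By (F5) and the persistence of transverse intersections, we may further assume that the two horseshoes are homoclinically related. Finally, (F1) gives a $C^\infty$-map $f$ in the remaining open set.

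This map satisfies (P1), (P2) and (P4). By Proposition \ref{prop_criterion}, it lies in the interior $\OC$ of the set of topologically mixing elements of $\Diff^1(M)$. Thus $\OC\cap\PH^\infty_{\vol}(M)$ is $C^1$-dense in $\PH^1_{\vol}(M)$, which proves the theorem for all $r$.
\end{proof}

\section{Examples}\label{sec_examples}

Let $A$ be a hyperbolic toral automorphism, and let $h$ be any conservative $C^1$-diffeomorphism of a closed connected manifold of positive dimension. For large $k$, the product $A^k\times h$ is partially hyperbolic. By Theorem \ref{thm_main}, it is a $C^1$-limit of conservative, robustly mixing diffeomorphisms, whatever the dynamics of $h$. For $h=\mathrm{id}$, the product itself has many disjoint invariant open sets. So (P2) cannot be omitted from Theorem \ref{thm_escape}.

A partially hyperbolic automorphism of a three-dimensional Heisenberg nilmanifold satisfies (P1), (P2) and (P3). Shi \cite{Shi} approximates it in the $C^1$-topology by structurally stable $C^\infty$-diffeomorphisms with one attractor and one repeller. Hence (P4) cannot be omitted from Proposition \ref{prop_criterion}, and $\OC$ cannot contain all accessible conservative systems. For the same reason, the neighborhood in Theorem \ref{thm_escape} must depend on $U$. On the other hand, Theorem \ref{thm_stable} shows that the physical measures on Shi's attractors converge to the Haar measure as the perturbation tends to zero.

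The time-one map of the geodesic flow on a closed negatively curved surface also satisfies (P1), (P2) and (P3). Thus almost every orbit of any sufficiently good $C^1$-approximation of it is equidistributed up to a prescribed error, even if the approximation changes at each step. Our results do not decide whether this particular map is $C^1$-robustly transitive.

\section{Remarks, interpretation and further directions}\label{sec_remarks}

\paragraph{Relation to invariance entropy.} Let $f$, $U$ and $\VC$ be as in Theorem \ref{thm_escape}, and consider a control system $x_{k+1}=g_k(x_k)$ whose inputs select maps $g_k\in\VC$. Let $Q$ be a compact set disjoint from $U$, and let $K\subset Q$ have positive volume. One input sequence keeps a set of volume at most $C\rme^{-cn}$ in $Q$ for $n$ steps. So at least $\vol(K)\rme^{cn}/C$ sequences are needed to keep all of $K$ in $Q$, and the invariance entropy of $(K,Q)$ is at least $c$. Unlike the bound in \cite{KD}, this requires no condition on the fibers of $Q$ and no subexponential growth in the center. It does not identify the value of the rate.

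\paragraph{Random perturbations.} In the setting of Theorem \ref{thm_stable}, choose the maps $g_k$ independently according to a probability law on $\VC$. If $\mu\ll\vol$ is a stationary measure, then Fubini's theorem and the ergodic theorem give $|\int\phi\rmd\mu-\int\phi\rmd\vol|\le\ep$. Thus the volume is stochastically stable under $C^1$-small noise, which need not be conservative or have mean zero.

\paragraph{The role of center bunching.} Property (P3) is used only to prove that $\GC=\{\vol\}$. The ergodic components of $\vol$ belong to $\GC$. Therefore, removing (P3) from Proposition \ref{prop_unique} would prove the conjecture of Pugh and Shub that accessibility implies ergodicity. Theorem \ref{thm_main} avoids this difficulty because it needs only the supports of the measures in $\GC$.

\paragraph{Further questions.} We have not proved density in the $C^r$-topology for $r>1$, nor minimality of the strong foliations as obtained in \cite{CP} for one-dimensional center. It would also be interesting to know whether $\OC$ can be chosen so that its $C^2$-elements have a unique physical measure with a basin of full volume. Finally, robust transitivity implies the existence of a dominated splitting \cite{BDP}. One may ask whether a dominated splitting can replace partial hyperbolicity in Theorem \ref{thm_main}.

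\section{Appendix}\label{sec_appendix}

\subsection{Miscellaneous}

Both lemmas below have analogues for $\WC^s$.

\begin{lemma}\label{lem_test}
A probability measure $\mu$ is $u$-Gibbs if and only if $\int\psi\rmd\mu=0$ for all $u$-test functions $\psi$.
\end{lemma}

\begin{proof}
Necessity is clear. For the converse, fix a $u$-box $B$ and a nonzero continuous function $b\ge0$ with compact support in $(-1,1)^{d_u}$. Regard $b$ as a function on $B$ and put $\hat b(t):=\int b\rmd p_t>0$. For a continuous function $\phi$ with compact support in $B$, put $\hat\phi(t):=\int\phi\rmd p_t$. Then $\phi-b\hat\phi/\hat b$ is a $u$-test function. Hence $\int\phi\rmd\mu=\int\hat\phi\rmd\hat\mu$, where $\hat\mu$ is the image of $(b/\hat b)\mu_{|B}$ under the projection to the coordinate $t$. This means that $\mu_{|B}=\int p_t\rmd\hat\mu(t)$.
\end{proof}

\begin{lemma}\label{lem_compare}
For each $u$-box $B$ there is a constant $C_B$ with the following property. Let $\mu$ be $u$-Gibbs, let $A,A'\subset B$ be Borel sets, and let $a,a'>0$. Suppose that every plaque $P_t$ meeting $A$ satisfies $\vol^u(P_t\cap A)\le a$ and $\vol^u(P_t\cap A')\ge a'$. Then $\mu(A)\le C_B(a/a')\mu(A')$.
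\end{lemma}

\begin{proof}
Let $C_B$ bound $\Delta(x,y)$ for $x,y$ in a common plaque. Then $p_t(A)\le C_B(a/a')p_t(A')$ for every $t$, and we integrate with respect to $\hat\mu$.
\end{proof}

\subsection{Charts and volume estimates}\label{sub_volume}

This subsection proves Lemma \ref{lem_volume}. We identify points near $x_k$ with vectors in $T_{x_k}M$ through the exponential map, and we use the norm $\|v\|:=\max\{|v^s|,|v^c|,|v^u|\}$. In these charts $f$ becomes a map $F_k$ with $F_k(0)=0$ and $\rmD F_k(0)=\rmD f(x_k)$. Its second derivatives are bounded independently of $x$ and $k$.

Fix a small $\eta>0$, depending only on $f$ and the functions in \eqref{eq_rates}. Increase $\kappa<1$ so that it also exceeds $\beta/m(\rmD f_{|E^u})$ and $\gamma/m(\rmD f_{|E^c})$ everywhere. Choose $\delta_1$ so that the following holds on the $\delta_1$-ball about $x_k$:
\begin{itemize}
\item $\|\rmD F_k(v)-\rmD F_k(0)\|\le\eta$;
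\item the local leaves of $\WC^u$ and $\WC^s$ are graphs of slope at most $\eta$ over $E^u(x_k)$ and $E^s(x_k)$, respectively, and on them the intrinsic distance is at most twice the distance in $M$;
\item $\|\rmD f_{|E^s}\|\le\alpha(x_k)$ and $m(\rmD f_{|E^u})\ge\beta(x_k)/\kappa$.
\end{itemize}
We take $\delta_0$ much smaller than $\delta_1$. By \eqref{eq_small}, all points considered below stay in these balls once $r$ is small. Constants $C$ depend only on $f$, while constants $C_K$ may also depend on $K$.

For $y\in\WC^s(x,\delta_0)$ and $z\in T(y,K)$, we have $d(f^kz,x_k)\le C_K\kappa^n+\delta_0\alpha_k$ for $0\le k\le n$. Since $\log J^u$ is H\"older continuous, this yields the distortion bound
\begin{equation}\label{eq_distortion}
  C_K^{-1}\le\prod_{k<n}\frac{J^u(f^kz)}{J^u(x_k)}\le C_K.
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem_volume}]
(i) Let $z'\in\WC^u(z,\delta_0)\cap T(y,K)$. By induction on $k\le n$, the points $f^kz$ and $f^kz'$ lie in a common local unstable leaf, and $d^u(f^kz,f^kz')\le4Kr\beta_k$. Hence $f^n$ maps $\WC^u(z,\delta_0)\cap T(y,K)$ into a leaf ball of radius $4Kr\beta_n$. The assertion follows from \eqref{eq_distortion}.

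(ii) Let $q_0$ be the intersection of the local unstable leaf of $z$ with $(E^s\oplus E^c)(x_0)$. Then $\|q_0\|\le Cr$ and $d^u(q_0,z)\le Cr$. Inductively, let $q_{k+1}$ be the intersection of the local unstable leaf of $F_k(q_k)$ with $(E^s\oplus E^c)(x_{k+1})$. The unstable component of $F_k(q_k)$ has norm at most $\eta\|q_k\|$. Therefore
\begin{equation*}
  \|q_{k+1}\|\le\bigl(\|\rmD f(x_k)_{|E^c}\|+\eta+\eta^2\bigr)\|q_k\|\le\beta(x_k)\|q_k\|,\qquad d^u(q_{k+1},f(q_k))\le C\|q_k\|.
\end{equation*}
In particular, $\|q_k\|\le Cr\beta_k$ for $0\le k\le n$.

Take $v\in\WC^u(q_n,r\beta_n)$ and put $\ell_k:=d^u(f^{k-n}v,q_k)/(r\beta_k)$. Then $\ell_n\le1$. At step $k$, the map $f^{-1}$ multiplies unstable distances by at most $\kappa/\beta(x_k)$. Hence $\ell_k\le\kappa(\ell_{k+1}+C)$, and backward induction gives $\ell_k\le C$ for all $k$. For a suitable $K_0$, it follows that
\begin{equation*}
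  f^{-n}\bigl(\WC^u(q_n,r\beta_n)\bigr)\subset\WC^u(z,K_0r)\cap T(x,K_0).
\end{equation*}
By \eqref{eq_distortion}, the set on the left has volume at least $V/C$. We increase $K_0$ accordingly.

(iii) In the chart at $x_0$, choose $z'$ on the local stable leaf of $z$ such that $z'-z$ and $y$ have the same stable component. Then $d^s(z,z')\le K_0\delta$, after increasing $K_0$ once more. Let $y_k,z_k,z_k'$ be the coordinates of $f^ky,f^kz,f^kz'$, and put $w_k:=z_k'-z_k-y_k$. We have
\begin{equation*}
  w_0^s=0,\qquad \|y_k\|+\|w_k\|\le C\alpha_k,\qquad \|z_k\|\le C_Kr\beta_k.
\end{equation*}
Now write
\begin{equation*}
  w_{k+1}=\bigl[F_k(z_k')-F_k(z_k+y_k)\bigr]+\bigl[F_k(z_k+y_k)-F_k(z_k)-F_k(y_k)+F_k(0)\bigr].
\end{equation*}
The second bracket has norm at most $C\|y_k\|\|z_k\|\le C_Kr\alpha_k\beta_k$. By the bunching inequality $\alpha\beta<\gamma$, this is at most $C_Kr\gamma_k$. Thus
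\begin{equation*}
  w_{k+1}=\rmD f(x_k)w_k+b_k,\qquad \|b_k\|\le\eta\|w_k\|+C_Kr\gamma_k.
\end{equation*}
Put $\hat w_k:=w_k/(r\gamma_k)$ and $S:=\max_{k\le n}\|\hat w_k\|$. We estimate the stable component forward in time and the center-unstable component backward:
\begin{equation*}
  \|\hat w^s_{k+1}\|\le\kappa\|\hat w^s_k\|+C\eta S+C_K,\qquad \|\hat w^{cu}_k\|\le\kappa\|\hat w^{cu}_{k+1}\|+C\eta S+C_K.
\end{equation*}
Here the constant in front of $\eta S$ is $1/\min\gamma$, so it does not depend on $\eta$. We have $\hat w_0^s=0$, and $\|\hat w_n\|\le C\alpha_n/(r\gamma_n)\le C$ by the choice of $n$. Summing the geometric series gives $S\le C\eta S/(1-\kappa)+C_K$. Since $\eta$ is small, $S\le C_K$.

As $\gamma<\beta$, we conclude that $\|z_k'-y_k\|\le\|z_k\|+\|w_k\|\le C_Kr\beta_k$ for $0\le k\le n$. Finally, each $z''\in\WC^s(z',r)$ satisfies $d(f^kz'',f^kz')\le r\alpha_k\le r\beta_k$. Hence $\WC^s(z',r)\subset T(y,K')$ for a constant $K'$ depending only on $K$ and $f$.
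\end{proof}

\end{document}
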